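\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoreme}[theorem]{Th\'eor\`eme}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\act}{\curvearrowright}
\newcommand{\Sh}{\mathsf{H}}
\newcommand{\hR}{h^{\mathrm{Rok}}}
\newcommand{\hS}{h^{\mathrm{sof}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}

\begin{document}
\title[Concise relations and entropy]{Concise equivalence relations and invariance of entropy under orbit equivalence}
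\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{ergodic theory, orbit equivalence, Rokhlin entropy, sofic entropy, graphings}

\begin{abstract}
We prove that Rokhlin entropy and maximal sofic entropy are orbit equivalence invariants for all free ergodic p.m.p.\ actions of a non-amenable group generated by two commuting infinite subgroups, and of any group in which such a subgroup is weakly normal. The second group is arbitrary and no integrability is required of the orbit equivalence. This establishes a conjecture of Bowen and Tucker-Drob for these groups.

\vskip 0.5\baselineskip
\noindent
\foreignlanguage{french}{Résumé en français. Relations d'équivalence concises et invariance de l'entropie par équivalence orbitale. Nous montrons que l'entropie de Rokhlin et l'entropie sofique maximale sont des invariants d'équivalence orbitale pour les actions libres ergodiques des produits non moyennables de groupes infinis, et d'une classe de groupes plus large. Cela démontre pour ces groupes une conjecture de Bowen et Tucker-Drob.}
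\end{abstract}

\maketitle

\selectlanguage{french}
\section{Version fran\c{c}aise abr\'eg\'ee}

Pour un groupe moyennable infini, la partition en orbites d'une action libre ergodique ne garde aucune trace de l'entropie. Bowen et Tucker-Drob \cite{BTD} ont conjecturé qu'elle la détermine au contraire entièrement dès que les actions Bernoulli du groupe sont superrigides au sens de Popa. Nous le démontrons lorsque cette rigidité provient de deux sous-groupes qui commutent.

\begin{theoreme}
Supposons que le groupe dénombrable $G$ contienne un sous-groupe non moyennable $H$ et un sous-groupe infini $K$ qui commutent, et que $HK$ soit wq-normal dans $G$. Si une action libre ergodique de $G$, préservant une mesure de probabilité, est orbitalement équivalente à une action libre d'un groupe dénombrable quelconque, alors les deux actions ont même entropie de Rokhlin et même entropie sofique maximale.
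\end{theoreme}

La preuve repose sur une propriété de la seule relation d'équivalence, que nous appelons \emph{concision}. Quel que soit le coloriage dénombrable des couples de points équivalents, on peut relier entre eux les points équivalents d'une section complète au moyen d'isomorphismes partiels monochromes dont les domaines ont une entropie totale arbitrairement petite. Nous l'obtenons grâce à une forme quantitative de l'argument de commutation de \cite{GTD}. Le cas général des groupes de Kazhdan n'est pas traité ici.

\selectlanguage{english}
\section*{English version}
\section{Entropy and orbit equivalence}

Let $G\act(X,\mu)$ be a free ergodic probability measure preserving (\emph{p.m.p.}) action of a countably infinite group on a standard probability space. Kolmogorov--Sinai entropy has two main extensions to this setting. The \emph{Rokhlin entropy} $\hR$ is the infimum of the Shannon entropies $\Sh(\cP)$ of the countable generating partitions \cite{Sew}. The \emph{sofic entropy} \cite{Bow10,Kerr} counts finite models of the action along a sofic approximation of $G$. Its supremum over all sofic approximations is the \emph{maximal sofic entropy} $\hS$, equal to $-\infty$ if there are no models.

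Two such actions $G\act(X,\mu)$ and $G'\act(X',\mu')$ are \emph{stably orbit equivalent}, with \emph{constant} $\kappa=\mu'(A_0')/\mu(A_0)$, if their orbit relations have isomorphic restrictions to non-null sets $A_0\subset X$ and $A_0'\subset X'$, with the normalized measures. \emph{Orbit equivalence} is the case $A_0=X$, $A_0'=X'$.

Orbit equivalence destroys entropy for amenable groups \cite{OW} and for free groups \cite{Bow11}. On the other hand, Popa's cocycle superrigidity theorems \cite{Popa07,Popa08} show that it preserves the base entropy of Bernoulli shifts for two classes of groups: those with an infinite normal subgroup with relative property (T), and those with a normal subgroup $HK$, where $H$ is non-amenable, $K$ is infinite and they commute. Bowen and Tucker-Drob \cite{BTD} conjectured that for Bernoulli superrigid groups, entropy is an orbit equivalence invariant of \emph{every} free ergodic action. They proved this for the weak Pinsker entropy, which only measures Bernoulli direct factors, and left it open for Rokhlin and sofic entropy.

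Other invariance theorems restrict the orbit equivalence. Austin \cite{Aus} treated integrable orbit equivalences between finitely generated amenable groups. Kerr and Li \cite{KL21} showed that $\hS$ is preserved if the cocycles have finite Shannon entropy and both groups are sofic and have a w-normal amenable subgroup which is neither locally finite nor virtually cyclic. For non-locally-finite products of two infinite groups, they obtained invariance under bounded orbit equivalence of uniquely ergodic, entropy regular actions \cite{KL23}.

We prove the conjecture, for both entropies, for a class of groups containing the whole of Popa's second class. A subgroup $L\le G$ is \emph{almost malnormal} if $L\cap g^{-1}Lg$ is finite for all $g\notin L$. An infinite subgroup is \emph{wq-normal} if it lies in no proper almost malnormal subgroup; infinite normal subgroups are examples.

\begin{theorem}[Invariance of entropy]\label{th:main}
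Let $G$ be a countable group such that
\begin{equation}\label{hyp}\tag{$*$}
\parbox{0.85\textwidth}{$G$ contains commuting subgroups $H$ and $K$, with $H$ non-amenable, $K$ infinite and $HK$ wq-normal in $G$.}
\end{equation}
If a free ergodic p.m.p.\ action $G\act X$ is stably orbit equivalent, with constant $\kappa$, to a free ergodic p.m.p.\ action $G'\act X'$ of any countable group, then
\[
\hR(G'\act X')=\kappa\,\hR(G\act X)\quad\text{and}\quad\hS(G'\act X')=\kappa\,\hS(G\act X).
\]
\end{theorem}

Thus, for a direct product of two infinite groups, entropy is an orbit equivalence invariant exactly when the product is non-amenable. To our knowledge this is new already for $\mathbf F_2\times\mathbb Z$ and $\mathbf F_2\times\mathbf F_2$. Neither $H$ nor $K$ has to act ergodically. Further examples are listed in Proposition~\ref{prop:examples}. We do not settle the conjecture for general Kazhdan groups; an obstacle is described in Section~\ref{sec:further}.

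The starting point is the non-approximability theorem of Gaboriau and Tucker-Drob \cite{GTD}, which extends a percolation theorem of Peres \cite{Per}. If a sub-relation contains most of the edges $(x,sx)$, for $s$ a generator of $H$, then it also contains most of the parallel edges $(kx,skx)$, \emph{uniformly in $k\in K$}. They deduce from this, by strong ergodicity, that a large enough sub-relation is everything on a large window, and they extend the conclusion by weak normality. We follow the same three steps, with isoperimetry in place of strong ergodicity, and we measure how much information is needed to join $x$ to $kx$. This yields graphings of small entropy (Theorem~\ref{th:concise}). The use of sparse graphings to compare entropies (Theorem~\ref{th:transfer}) comes from \cite{Aus,KL21}.

\section{Concise equivalence relations}

All sets and maps are Borel, and null sets are ignored. Let $\cR$ be a standard p.m.p.\ equivalence relation on $(X,\mu)$. A \emph{complete section} is a set meeting every class. A \emph{graphing} is a countable family $\Phi=(\phi_i\colon D_i\to X)$ of partial isomorphisms with graphs in $\cR$, and $\cR_\Phi$ is the relation it generates. We refer to \cite{KM} for these notions, for the marker lemma, and for Borel colourings and maximal independent sets in graphs of bounded degree. For $t\in[0,1]$ put
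\[
\eta(t)=t(1-\log t),\qquad\theta(t)=t(2-\log t)^2 .
\]
Both functions are increasing and concave, and vanish at $0$. We have $\theta(tt')\le\theta(t)\theta(t')$ and $\Sh(\{D,X\setminus D\})\le\eta(\mu(D))$. The \emph{entropy} of $\Phi$ is $\Ent(\Phi)=\sum_i\eta(\mu(D_i))$.

\begin{definition}[Conciseness]
A \emph{colouring} of $\cR$ is a map $\tau$ from $\cR$ to a countable set. A graphing is \emph{monochromatic} if $\tau$ is constant on the graph of each of its members. The relation $\cR$ is \emph{concise} if, for every colouring and every $\epsilon>0$, there are a complete section $A$ and a monochromatic graphing $\Phi$ with $\cR\res A\subset\cR_\Phi$ and $\Ent(\Phi)<\epsilon$.
\end{definition}

\begin{theorem}[Commutation implies conciseness]\label{th:concise}
If $G$ satisfies \eqref{hyp}, the orbit relation of every free p.m.p.\ action of $G$ is concise.
\end{theorem}

Until the end of the proof we fix a free p.m.p.\ action of $G$, with orbit relation $\cR$, and a colouring $\tau$. For $L\le G$, let $\cR_L$ be the orbit relation of $L$ and $\cI_L$ the $\sigma$-algebra of $L$-invariant sets. Write $g|D=\{(x,gx):x\in D\}$. Every $P\subset\cR$ is uniquely a union $\bigsqcup_g g|D_g$. Its \emph{mass} is $\sum_g\mu(D_g)$, and we set
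\[
\Theta(P)=\sum_g\theta(\mu(D_g)).
\]
This quantity does not involve $\tau$. For a sub-relation $\cE$, set
\[
\ent(P\mid\cE)=\inf\{\Ent(\Phi):\Phi\text{ monochromatic},\ P\subset\cE\vee\cR_\Phi\},
\]
and omit $\cE$ if it is trivial. This is monotone and countably subadditive in $P$, and depends only on the relation generated by $P$. Moreover $\ent(P\mid\cE)\le\ent(P\mid\cE')+\ent(\cE'\mid\cE)$.

Call $P$ \emph{tame} if there is a constant $C$ such that $\ent(g|D)\le C\,\theta(\mu(D))$ whenever $g|D\subset P$. Then $\ent\le C\,\Theta$ on the subsets of $P$. The diagonal is tame, and so are inverses and finite unions of tame sets. We shall find a wq-normal subgroup $L$ such that $\cR_L$ is tame on large sets and is generated, on a complete section, by a set with small $\Theta$.

The first lemma is a familiar device from the theory of cost \cite{Gab00}.

\begin{lemma}[Sprinkling]\label{lem:sprinkle}
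Let $\cE\subset\cR$ be a sub-relation, $g\in G$ and $D\subset X$. Suppose that for each $x\in D$ there are infinitely many $y$ with $x\,\cE\,y$ and $gx\,\cE\,gy$. Then $\ent(g|D\mid\cE)=0$.
\end{lemma}

\begin{proof}
The two conditions on $(x,y)$ define an equivalence relation $\mathcal T$. Split $D$ into sets $D_1,D_2,\dots$ on which $\tau(x,gx)$ is constant. By recurrence $\mathcal T\res D_j$ is aperiodic, so it has a complete section $D_j'$ with $\eta(\mu(D_j'))<2^{-j}\epsilon$. The maps $g|D_j'$, together with $\cE$, join $x$ to $gx$ for all $x\in D$.
\end{proof}

Let $H\le G$ be a non-amenable subgroup with a finite symmetric generating set $S\ni e$. Fix $\iota>0$ with $|SU\setminus U|\ge\iota|U|$ for all finite $U\subset H$, and put
\[
\lambda=1+\frac{\iota}{3|S|},\qquad M=1+\frac{3|S|}{\iota}.
\]
Subsets of $X$ carry the graph induced by the edges $\{x,sx\}$, $s\in S$. The next lemma is essentially due to Benjamini, Lyons and Schramm \cite{BLS}.

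\begin{lemma}[Pruning]\label{lem:prune}
Every $O\subset X$ has a subset $O^*$ in which all balls of radius $n$ have at least $\lambda^n$ points, for all $n$, and such that
\[
\mu(X\setminus O^*\mid\cI_H)\le M\,\mu(X\setminus O\mid\cI_H).
\]
\end{lemma}

\begin{proof}
Let $b(W)=\sum_{s\in S}\mu(W\setminus s^{-1}W)$, so that $b(W)\le|S|\,\mu(X\setminus W)$. Say that a finite set $Ux\subset W$, with $U\subset H$, is \emph{loose in $W$} if fewer than $\iota|U|/3$ edges join it to the rest of $W$. More than $2\iota|U|/3$ edges then join it to $X\setminus W$. So deleting from $W$ a family of disjoint, non-adjacent loose sets lowers $b$ by at least $\iota/3$ times the measure deleted.

For each finite $U\subset H$, partition $X$ into finitely many sets $E$ such that the sets $SUx$, $x\in E$, are disjoint. List all the pairs $(U,E)$, each infinitely often. Start from $O$, and at step $(U,E)$ delete those $Ux$, $x\in E$, which are loose in the current set. The limit $O^*$ has no loose subset, since such a subset would be loose at all late steps. Hence each ball of $O^*$ is at least $\lambda$ times larger than the preceding one. Also
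\[
\tfrac\iota3\,\mu(O\setminus O^*)\le b(O)\le|S|\,\mu(X\setminus O).
\]
The same computation holds inside every $H$-invariant set, which gives the conditional inequality.
\end{proof}

Commutation enters now.

\begin{proposition}[Ladders]\label{prop:ladder}
Let $H\le G$ be finitely generated and non-amenable, and let $K\le G$ commute with $H$. For every $\delta\in(0,1)$ there are a set $Z$ with $\mu(Z)\ge1-\delta$ and sets $X_k$, $k\in K$, such that:
\begin{enumerate}
\item[(i)] $\mu(X\setminus X_k)\le\delta$, and $\mu(X\setminus X_k\mid\cI_H)\le\delta$ on $Z\cap k^{-1}Z$;
\item[(ii)] $\bigcup_{k\in K}k|X_k$ is tame.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a finite set $I$ of colours such that
\[
O=\{x:\tau(x,sx)\in I\text{ for all }s\in S\}
\]
has measure at least $1-\delta^2/(2M)$. Let $u=\mu(X\setminus O\mid\cI_H)$, $Z=\{u\le\delta/(2M)\}$ and $X_k=(O\cap k^{-1}O)^*$. As $k$ commutes with $H$, we have $\mu(X\setminus X_k\mid\cI_H)\le M(u+u\circ k)$. This gives (i), and Markov's inequality gives $\mu(Z)\ge1-\delta$.

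Let $D\subset X_k$ have measure $t>0$. For each $n$, let $N_n$ be a maximal subset of $X_k$ whose points are at mutual distance $>2n$ in the graph $X_k$. Then $\mu(N_n)\le\lambda^{-n}$, and each point of $X_k$ is within $2n$ of $N_n$. Let $n_0\ge0$ be least with $\lambda^{-n_0}\le t$. Using shortest paths in $X_k$, join each point of $D$ to $N_{n_0}$, and each point of $N_n$ to $N_{n+1}$ for $n\ge n_0$. The union $W\supset D$ of these paths satisfies
\[
\mu(W)\le(2n_0+1)t+\sum_{n\ge n_0}(2n+3)\lambda^{-n}\le C_1\,t(1-\log t),
\]
where $C_1$ depends only on $\lambda$. The component in $W$ of a point of $D$ meets every $N_n$ with $n\ge n_0$. It is therefore infinite, by the Borel--Cantelli lemma.

Let $\cE$ be generated by the maps $s|(W\cup kW)$, $s\in S$. Since $W\cup kW\subset O$, these split into at most $|S||I|$ monochromatic pieces. With $w=\mu(W\cup kW)\ge t$ we get
\[
\ent(\cE)\le|S||I|\,\eta(w)\le|S||I|\,w(1-\log t)\le2C_1|S||I|\,\theta(t).
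\]
By commutation, $k$ carries a path in $W$ to a path in $kW$. So Lemma~\ref{lem:sprinkle} applies and gives $\ent(k|D\mid\cE)=0$. The resulting bound on $\ent(k|D)$ does not depend on $k$.
\end{proof}

\begin{proposition}[Windows]\label{prop:window}
Let $H$ and $K$ be as in Proposition~\ref{prop:ladder}. Assume either that $K$ is amenable and $L=K$, or that $K$ is finitely generated and non-amenable and $L=HK$. Then there are sets $B$ of measure arbitrarily close to $1$ such that $\cR_L\res B$ is tame.
\end{proposition}

\begin{proof}
We use the following criterion. Let $P$ be tame with constant $C$, and let $P'\subset\cR$. Suppose that whenever $g|D\subset P'$ and $\mu(D)>0$, there is a factorization $g=g_3g_2g_1$ such that the path
\[
x,\quad g_1x,\quad g_2g_1x,\quad gx
\]
has its three steps in $P$ for at least a third of the $x\in D$. Then $P'$ is tame. Indeed, iterating on what remains of $D$ gives
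\[
\ent(g|D)\le3C\sum_{j\ge0}\theta\bigl((2/3)^j\mu(D)\bigr)\le3C\,\theta(\mu(D))\sum_{j\ge0}\theta\bigl((2/3)^j\bigr).
\]
Backward and trivial steps are allowed, since we may enlarge $P$. Now fix $\delta<1/5$ and take $Z$ and $(X_k)$ from Proposition~\ref{prop:ladder}.

\smallskip
\emph{The amenable case.} Let $m$ be a right invariant mean on $K$. The set function $E\mapsto\int\mu(E\setminus X_l)\,dm(l)$ is additive and bounded by $\mu$. It thus has a density $f$, and $\int f\,d\mu\le\delta$. Let $B=\{f\le1/4\}$, so that $\mu(B)\ge1-4\delta$. For non-null $D\subset B\cap k^{-1}B$,
\[
\int\bigl[\mu(D\setminus X_l)+\mu(kD\setminus X_{lk^{-1}})\bigr]\,dm(l)\le\tfrac12\mu(D).
\]
So the criterion holds with the path $x,\ lx,\ kx$, for a suitable $l$.

\smallskip
\emph{The non-amenable case.} Proposition~\ref{prop:ladder}, with $H$ and $K$ exchanged, gives sets $Y_h$ of measure at least $1-\delta$ such that $\bigcup_{h\in H}h|Y_h$ is tame. Let $m$ be a mean on $H$ which is a cluster point of the convolution powers of the uniform measure on $S$. By the mean ergodic theorem,
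\begin{equation}\label{eq:mean}
\int\mu(D\cap h^{-1}E)\,dm(h)=\int_D\mu(E\mid\cI_H)\,d\mu\qquad\text{for all }D,E\subset X.
\end{equation}
Let $f$ be the density of $E\mapsto\int\mu(E\setminus Y_h)\,dm(h)$ and put $B_K=Z\cap\{f\le1/5\}$. Then $\mu(B_K)\ge1-6\delta$. For non-null $D\subset B_K\cap k^{-1}B_K$, \eqref{eq:mean} and Proposition~\ref{prop:ladder}(i) give
\[
\int\bigl[\mu(D\setminus Y_h)+\mu(D\setminus h^{-1}X_k)+\mu(kD\setminus Y_h)\bigr]\,dm(h)\le\tfrac35\mu(D).
\]
The paths $x,\ hx,\ khx=hkx,\ kx$ show that $\cR_K\res B_K$ is tame. Symmetrically, $\cR_H\res B_H$ is tame for some $B_H$ of measure at least $1-6\delta$.

Put $B_0=B_H\cap B_K$ and $B=B_0\cap\{\mu(B_0\mid\cI_K)\ge3/4\}$. Then $\mu(B)\ge1-60\delta$. Let $g=hk$, and let $D\subset B\cap g^{-1}B$ be non-null. We have $\mu(B_0\mid\cI_K)\ge3/4$ on $D$ and on $hD=k^{-1}gD$. By the analogue of \eqref{eq:mean} for $K$, some $l\in K$ satisfies $lx\in B_0$ and $lhx\in B_0$ for at least a third of the $x\in D$. For these $x$, the path $x,\ lx,\ hlx=lhx,\ gx$ has its steps in the tame set $(\cR_H\cup\cR_K)\res B_0$.
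\end{proof}

The colouring plays no role in the next statement. In case (c), the sets $F$ and the random centres are adapted from the proofs that products have fixed price one, by Khezeli \cite{Khe} and Slutsky \cite{Slu}. We add a connected core $N\subset F$, which allows all the edges to be short.

\begin{proposition}[Short generating sets]\label{prop:short}
Let $L\le G$ be of one of the following types:
\begin{enumerate}
\item[(a)] infinite and locally finite;
\item[(b)] infinite, finitely generated and amenable;
\item[(c)] $L=HK$, where $H$ and $K$ are commuting finitely generated non-amenable subgroups with $H\cap K$ finite.
\end{enumerate}
Then there are complete sections $A$ for $\cR_L$, and sets $P\subset\cR_L\res A$ generating $\cR_L\res A$, with $\Theta(P)$ arbitrarily small.
\end{proposition}

\begin{proof}
If $P$ has mass at most $q\le1$ and involves at most $Q$ group elements, then by concavity
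\begin{equation}\label{eq:jensen}
\Theta(P)\le q\bigl(2+\log(Q/q)\bigr)^2 .
\end{equation}

(a) Write $L$ as a strictly increasing union of finite groups, with $L_{j+1}=\langle L_j,l_j\rangle$. Choose decreasing fundamental domains $A_j$ for the $L_j$. In each $L_{j+1}$-orbit, the points of $A_j$ form a connected graph for the edges $(x,y)$ with $y\in L_jl_jL_jx$. Let $P_j$ consist of one spanning tree per orbit. Its mass is at most $1/|L_j|$, so $\Theta(P_j)\le|L_j|^{-1}(2+3\log|L_j|)^2$. This is summable, because $|L_{j+1}|\ge2|L_j|$. Take $A=A_{j_0}$ and $P=\bigcup_{j\ge j_0}P_j$ with $j_0$ large.

(b) Let $\Sigma\ni e$ be a finite symmetric generating set, $r\ge1$ and $v=|\Sigma^r|$. Let $A$ be maximal such that the balls $\Sigma^rx$, $x\in A$, are disjoint. Then $\mu(A)\le1/v$, and the set $P'$ of pairs of points of $A$ at distance at most $4r+1$ generates $\cR_L\res A$. Since $\cR_L$ is hyperfinite \cite{OW}, there is a finite sub-relation $\cE$ such that $P'\setminus\cE$ has mass at most $1/v$. Let $P$ consist of $P'\setminus\cE$ and a spanning tree of each component of $P'\cap\cE$. Apply \eqref{eq:jensen} with $q=2/v$ and $Q=v^5$, and let $r\to\infty$.

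(c) Keep $S$ and $\iota$ as above. Let $T\ni e$ be a finite symmetric generating set of $K$, and let $\Sigma=S\cup T$. Take $r$ large, $n=2^r$ and $v=|S^{r+n}|$. For $r<i\le r+n$, let $j(i)\ge0$ be the largest integer with $|S^i||T^{j(i)}|\le v$. This product then exceeds $v/|T|$. Put
\[
N=\bigcup_iS^{i-r}T^{j(i)},\qquad F=S^rN=\bigcup_iS^iT^{j(i)} .
\]
The set $N$ is connected in the Cayley graph of $(L,\Sigma)$. For some $c>0$ independent of $r$,
\begin{equation}\label{eq:sizes}
|F|\ge cnv,\qquad|N|\le(1+\iota)^{-r}nv,\qquad|F^{-1}\Sigma F|\le2n|S||T|v^2 .
\end{equation}
For the first inequality, the sets $(S^i\setminus S^{i-1})\times T^{j(i)}$ are disjoint, $|S^i\setminus S^{i-1}|\ge\frac{\iota}{1+\iota}|S^i|$, and the map $H\times K\to L$ is $|H\cap K|$-to-one. The second follows from $|S^{i}|\ge(1+\iota)|S^{i-1}|$. For the third, $F^{-1}\Sigma F$ is covered by the sets $S^{i+i'+1}T^{j(i)+j(i')+1}$, each of size at most $|S||T|v^2$. Those with a given value of $i+i'$ are nested, and there are fewer than $2n$ such values.

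Let $p=r/|F|$. Every free p.m.p.\ action of $L$ weakly contains the Bernoulli shifts \cite{AW}. In particular, there is a set $\Pi\subset X$ whose translates by a prescribed finite subset of $L$ have joint law as close as we wish to that of independent events of probability $p$. We can thus arrange that
\[
\mu(\Pi)\le2p,\qquad\mu(X\setminus F\Pi)\le2e^{-r},\qquad\mu(\Pi\cap g^{-1}\Pi)\le2p^2
\]
for all $g\in F^{-1}\Sigma F\setminus\{e\}$. Put $A=N\Pi\cup(X\setminus F\Pi)$. Choose $\rho\colon X\to A$, equal to the identity on $A$, so that each $x\in F\Pi$ satisfies $x\in Fz$ and $\rho(x)\in Nz\cap S^rx$ for some $z\in\Pi$. Let $P$ consist of the following edges.
\begin{itemize}
\item[--] For each $z\in\Pi$, the edges of a spanning tree of $Nz$ in the $\Sigma$-graph.
\item[--] For all distinct $z,z'\in\Pi$ with $z'\in F^{-1}\Sigma Fz$, one edge from $Nz$ to $Nz'$ given by an element of $\Sigma^{2r+1}$. It exists because $F=S^rN$.
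\item[--] For $x\notin F\Pi$ and $\sigma\in\Sigma$, the edge $(x,\rho(\sigma x))$.
\end{itemize}
Then $P$ joins $\rho(x)$ to $\rho(\sigma x)$ for all $x\in X$ and $\sigma\in\Sigma$, so it generates $\cR_L\res A$. By \eqref{eq:sizes}, its mass is at most
\[
q=\frac{2r}{c(1+\iota)^r}+\frac{4|S||T|r^2}{c^2\,2^r}+2|\Sigma|e^{-r}.
\]
This decays exponentially in $r$, so \eqref{eq:jensen} with $Q=|\Sigma|^{2r+1}$ finishes the proof.
\end{proof}

We now move these generating sets into the windows.

\begin{proposition}[From windows to complete sections]\label{prop:move}
Suppose that an infinite subgroup $L\le G$ satisfies the conclusions of Propositions~\ref{prop:window} and~\ref{prop:short}. Then there are complete sections $A$ for $\cR_L$ with $\ent(\cR_L\res A)$ arbitrarily small.
\end{proposition}

\begin{proof}
We can partition $X$ into countably many non-null $L$-invariant sets $Z$, for each of which there is a set $B$ with $\cR_L\res B$ tame and $\mu(B\mid\cI_L)\ge2/3$ on $Z$. By subadditivity it suffices to treat one such $Z$. Let $C$ be the tameness constant of $\cR_L\res B$.

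Let $A$ and $P=\bigsqcup g|D_g$ be given by Proposition~\ref{prop:short} and restricted to $Z$. Write $t_g=\mu(D_g)$, omitting the $g$ with $t_g=0$, and $\Theta=\Theta(P)$. The measure
\[
\nu=\sum_g\frac{\theta(t_g)}{t_g}\bigl(\mu\res D_g+\mu\res gD_g\bigr)
\]
has total mass $2\Theta$. It is equivalent to $\mu\res A$, since $\cR_L\res A$ is aperiodic and generated by $P$.

The function $\mu(B\mid\cI_L)$ is an $L^2$-limit of convex combinations of translates of $1_B$. Hence for each $E\subset A$ there is $l\in L$ with $\nu(E\cap l^{-1}B)\ge\nu(E)/2$. Choose $l_0,l_1,\dots$ successively in this way, so that the index $J(x)=\min\{j:l_jx\in B\}$ satisfies $\nu(J\ge j)\le2^{1-j}\Theta$. Put $\rho(x)=l_{J(x)}x$. Then $\rho(A)\subset B$ meets every $L$-orbit in $Z$, and $P'=(\rho\times\rho)(P)$ generates $\cR_L\res\rho(A)$.

Let $q_{gij}$ be the proportion of the $x\in D_g$ with $J(x)=i$ and $J(gx)=j$. On these points $\rho\times\rho$ replaces $g$ by $l_jgl_i^{-1}$. We have
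\[
\sum_g\theta(t_g)q_{gij}\le\nu(J\ge\max(i,j))\le2^{1-\max(i,j)}\Theta .
\]
Submultiplicativity of $\theta$, and Jensen's inequality with the weights $\theta(t_g)/\Theta$, give
\[
\Theta(P')\le\sum_{i,j}\sum_g\theta(t_g)\theta(q_{gij})\le\Theta\sum_{i,j}\theta\bigl(\min(1,2^{1-\max(i,j)})\bigr)=C_0\Theta,
\]
with an absolute constant $C_0<\infty$. Thus $\ent(\cR_L\res\rho(A))\le CC_0\Theta$. As $C$ was fixed before $P$ was chosen, this is arbitrarily small.
\end{proof}

\begin{proposition}[Extension from a wq-normal subgroup]\label{prop:wq}
If $L$ is wq-normal in $G$ and $A$ is a complete section for $\cR_L$, then $\ent(\cR\res A\mid\cR_L\res A)=0$.
\end{proposition}

\begin{proof}
Consider the subgroups $L'\supset L$ with $\ent(\cR_{L'}\res A\mid\cR_L\res A)=0$. As $G$ is countable, this family is closed under unions of chains. Let $L'$ be a maximal member, and let $Q$ be the set of $g$ such that $L'\cap g^{-1}L'g$ is infinite. It is symmetric and $L'QL'=Q\supset L'$.

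Let $g\in Q$ and $D=A\cap g^{-1}A$. By recurrence, each $x\in D$ has $lx\in D$ for infinitely many $l\in L'\cap g^{-1}L'g$. Lemma~\ref{lem:sprinkle} gives $\ent(g|D\mid\cR_{L'}\res A)=0$. These maps $g|D$ generate $\cR_{\langle Q\rangle}\res A$, because the intermediate points of a $Q$-path can be moved into $A$ by $L'$. By maximality $Q=L'$. So $L'$ is almost malnormal, and $L'=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:concise}]
Let $H$ and $K$ be as in \eqref{hyp}, and choose a finitely generated non-amenable $H_0\le H$. If $K$ has an infinite amenable subgroup, it has a subgroup $L$ of type (a) or (b). Otherwise it has a finitely generated non-amenable subgroup $K_0$. The abelian group $H_0\cap K_0$ is then finite, and $L=H_0K_0$ is of type (c). In all cases Propositions~\ref{prop:window}, \ref{prop:short} and~\ref{prop:move} apply to $L$.

Moreover $L\cap K$ is infinite. So an almost malnormal subgroup containing $L$ contains $H$, then $K$, and hence equals $G$. Thus $L$ is wq-normal, and Proposition~\ref{prop:wq} completes the proof.
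\end{proof}

\begin{proposition}[Examples]\label{prop:examples}
The following groups satisfy \eqref{hyp}:
\begin{enumerate}
\item non-amenable groups with infinite centre;
\item non-amenable Baumslag--Solitar groups $\langle a,t\mid ta^pt^{-1}=a^q\rangle$;
\item non-abelian right-angled Artin groups with connected defining graph;
\item torsion-free non-amenable inner amenable groups.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $H=G$ and let $K$ be the centre.

(2) As in \cite{GTD}, take a finitely generated non-amenable subgroup $H$ of the kernel of the modular homomorphism. It centralizes some $K=\langle a^k\rangle$ with $k\ge1$, and $G$ commensurates $K$.

(3) There is an induced path $u,v,w$. Take $H=\langle u,w\rangle$ and $K=\langle v\rangle$. An almost malnormal subgroup containing a vertex contains its neighbours.

(4) We argue as in \cite{TD}. Let $m$ be an atomless conjugation invariant mean. If $L\le G$ is non-amenable, then $m$-almost every element has non-amenable centralizer in $L$, since an action of $L$ with amenable stabilizers has no invariant mean. Pick $g\ne e$ with non-amenable centralizer $H$ in $G$, and let $K=\langle g\rangle$. An almost malnormal $L\supset H$ has $m(L)=1$. It then meets each of its conjugates in an infinite set, so $L=G$.
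\end{proof}

\section{Entropy of actions with concise orbit relation}

Theorem~\ref{th:main} follows from Theorem~\ref{th:concise} and the next statement.

\begin{theorem}[Conciseness determines entropy]\label{th:transfer}
Let $G\act(X,\mu)$ and $G'\act(X',\mu')$ be free ergodic p.m.p.\ actions of countably infinite groups, stably orbit equivalent with constant $\kappa$. If the orbit relation $\cR$ of $G$ is concise, then $h(G'\act X')=\kappa\,h(G\act X)$ for $h=\hR$ and for $h=\hS$.
\end{theorem}

\begin{proof}
Identify $A_0$ with $A_0'$, so that $\mu'=\kappa\mu$ on this set, and fix $\epsilon>0$.

\smallskip
\emph{A common graphing.} Choose $l\colon X\to G$ with $r(x):=l(x)x\in A_0$. Colour $(x,gx)$ by $(g,l(x),l(gx),g')$, where $g'\in G'$ is defined by $g'r(x)=r(gx)$. The map $r\times r$ sends a partial isomorphism with domain $D$ and constant colour $(g,l_1,l_2,g')$ to
\[
l_2gl_1^{-1}|l_1D=g'|l_1D .
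\]
By conciseness we obtain a non-null $A\subset A_0$ and a graphing $\Phi$ inside $A_0$, with members $g_i|D_i=g_i'|D_i$, such that $\cR\res A\subset\cR_\Phi$ and $\Ent(\Phi)$ is arbitrarily small. We may shrink $A$ at will. Since $\eta(\kappa t)\le\kappa(1+|\log\kappa|)\eta(t)$, we can assume that
\begin{equation}\label{eq:small}
\eta(\mu(A))+\sum_i\eta(\mu(D_i))<\epsilon,\qquad\eta(\mu'(A))+\sum_i\eta(\mu'(D_i))<\epsilon .
\end{equation}
From now on the two actions play symmetric roles, so one inequality suffices for each entropy.

Let $\cQ$ and $\cQ'$ be the partitions of $X$ and $X'$ generated by $A$ and the $D_i$. They are countable by Borel--Cantelli, and have Shannon entropy less than $\epsilon$. Let $\cF$ and $\cF'$ be the $G$-invariant and $G'$-invariant $\sigma$-algebras that they generate. The set
\[
A_{g,g'}=\{a\in A:ga=g'a\in A\}
\]
belongs to both $\cF$ and $\cF'$. Indeed, by freeness it is the union of the sets $A\cap w^{-1}(A)$, over the words $w$ in $\Phi^{\pm1}$ whose values in $G$ and $G'$ are $g$ and $g'$.

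Enumerate $G=\{u_0=e,u_1,\dots\}$ and put
\[
C_j=\{a\in A:u_i^{-1}u_ja\notin A\text{ for all }i<j\},
\]
so that $C_0=A$ and $X=\bigsqcup_ju_jC_j$. Define $u_j'$ and $C_j'$ for $G'\act X'$ in the same way. The sets $C_j$ and $C_j'$ lie in the $\sigma$-algebra generated by the $A_{g,g'}$, hence in both $\cF$ and $\cF'$.

\smallskip
\emph{Rokhlin entropy.} Let $\cP$ be a generating partition for $G\act X$ with $\Sh(\cP)<\infty$. For $a\in A$, let $w(a)$ be the word listing the atoms $\cP(u_ja)$, for the indices $j$ with $a\in C_j$, in increasing order. Let $w$ be the empty word on $X'\setminus A$.

The length $\ell$ of $w$ has integral $\kappa$ and is supported on $A$. A law on the positive integers with mean $m$ has entropy at most $1+\log m$. With $\alpha=\mu'(A)$, this gives
\[
\Sh(\ell)\le\eta(\alpha)+\alpha\bigl(1+\log(\kappa/\alpha)\bigr),
\]
which is less than $\epsilon$ if $A$ was taken small enough. Compare the law of $w$ given $\ell$ with the product law on $\cP^{\ell}$. Gibbs' inequality yields
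\[
\Sh(w\mid\ell)\le\kappa\sum_j\int_{C_j}-\log\mu(\cP(u_ja))\,d\mu(a)=\kappa\,\Sh(\cP).
\]

The $G'$-invariant $\sigma$-algebra generated by $\cQ'$ and $w$ contains the $C_j$, and hence the sets $C_j\cap u_j^{-1}P$ for $P\in\cP$. It therefore contains
\[
A\cap g^{-1}P=\bigcup_{j,g'}A_{u_j^{-1}g,\,g'}\cap g'^{-1}(C_j\cap u_j^{-1}P)
\]
for every $g\in G$. So it contains all subsets of $A$, and by ergodicity all subsets of $X'$. We conclude that $\hR(G'\act X')\le\kappa\,\Sh(\cP)+2\epsilon$.

\smallskip
\emph{Sofic entropy.} We use Kerr's description \cite{Kerr} in the following sequential form. Fix a countable $G$-invariant algebra $\cS$ generating the Borel sets of $X$. Let $\sigma=\sigma^{(n)}\colon G\to\mathrm{Sym}(V_n)$ be a sofic approximation. A \emph{model} is a sequence of non-empty sets $\Omega_n$ of maps $\varphi\colon V_n\to X$ such that, for all $E\in\cS$ and $g\in G$,
\[
|\varphi^{-1}E|/|V_n|\to\mu(E)\qquad\text{and}\qquad\varphi^{-1}(gE)\approx\sigma_g\varphi^{-1}E .
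\]
Here $\approx$ means equality up to $o(|V_n|)$ points, and all limits are uniform in $\varphi\in\Omega_n$. The \emph{rate} of the model on a finite partition $\cP\subset\cS$ is
\[
\liminf_n|V_n|^{-1}\log|\{\cP\circ\varphi:\varphi\in\Omega_n\}| .
\]
Sofic entropy may be computed in any generating algebra \cite{Kerr}. By diagonal extraction, $\hS$ is therefore the supremum of the rates, over all $\sigma$, all models and all $\cP$, whatever the choice of $\cS$.

Choose such algebras $\cS$ on $X$ and $\cS'$ on $X'$, containing $A$ and all the sets $D_i$, $A_{g,g'}$, $C_j$, $C_j'$, and having the same trace on $A$. This is achieved by enlarging them alternately, countably many times. Consider a model for $G\act X$ with rate $\beta$ on $\cP$.

By \eqref{eq:small} and Stirling's formula, if $i_n\to\infty$ slowly enough, the tuple $(\varphi^{-1}A,(\varphi^{-1}D_i)_{i\le i_n})$ eventually takes at most $e^{\epsilon|V_n|}$ values. Shrink $\Omega_n$ so that it takes a single value, while the rate stays at least $\beta-\epsilon$. Fix $\psi\in\Omega_n$ and write $\widehat E=\psi^{-1}E$. Each $E\in\cS\cap\cF$ is approximated in measure by Boolean combinations of translates of $A$ and the $D_i$. Hence
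\begin{equation}\label{eq:frozen}
\varphi^{-1}E\approx\widehat E\qquad(E\in\cS\cap\cF).
\end{equation}

Put $V_n'=\bigsqcup_{j\le j_n}\{j\}\times\widehat{C_j'}$, where $j_n\to\infty$ so slowly that
\[
\sum_{j\le j_n}\Bigl|\,|\widehat{C_j'}|/|V_n|-\mu(C_j')\Bigr|\to0 .
\]
Then $|V_n'|/|V_n|\to1/\kappa$. For $g'\in G'$, $g\in G$ and $j,k\ge0$, let
\[
E(g';j,k,g)=C_j'\cap A_{g,\,u_k'^{-1}g'u_j'}\cap g^{-1}C_k'\ \in\ \cS\cap\cF .
\]
On this set $g'u_j'a=u_k'(ga)$. For fixed $g'$ and $j$, these sets partition $C_j'$. For fixed $g'$ and $k$, their images $gE(g';j,k,g)$ partition $C_k'$. Consequently the rule
\[
\sigma'_{g'}(j,v)=(k,\sigma_gv)\qquad\text{for }v\in\psi^{-1}E(g';j,k,g),
\]
applied to a slowly growing finite set of triples $(j,k,g)$, defines an injection into $V_n'$ outside $o(|V_n|)$ points of $V_n'$. Extend it to a permutation.

This gives a sofic approximation of $G'$. If $a\in E(g_1';j,k,g_1)$ and $g_1a\in E(g_2';k,l,g_2)$, then $a\in E(g_2'g_1';j,l,g_2g_1)$. So $\sigma'$ inherits asymptotic multiplicativity from $\sigma$. It also inherits asymptotic freeness, since $E(g';j,j,e)$ is null for $g'\ne e$.

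Each $\varphi\in\Omega_n$ maps $\widehat A$ into $A$, so we can define $\varphi'\colon V_n'\to X'$ by $\varphi'(j,v)=u_j'\varphi(v)$. Let $E'\in\cS'$. By \eqref{eq:frozen}, for each fixed $j$,
\[
\{v:(j,v)\in\varphi'^{-1}E'\}\approx\varphi^{-1}(C_j'\cap u_j'^{-1}E').
\]
Summing over $j$ gives $|\varphi'^{-1}E'|/|V_n'|\to\mu'(E')$. For $E=E(g';j,k,g)$ we have
\[
g(E\cap u_j'^{-1}E')=gE\cap u_k'^{-1}g'E' .
\]
Applying $\varphi^{-1}$ and using \eqref{eq:frozen} gives $\varphi'^{-1}(g'E')\approx\sigma'_{g'}\varphi'^{-1}E'$. So the maps $\varphi'$ form a model for $G'\act X'$.

It remains to count. Let $\cP'$ be the finite partition of $X'$ generated by the sets $C_j\cap u_j^{-1}P$, for $j\le J$ and $P\in\cP$. The restriction of $\cP'\circ\varphi'$ to $\{0\}\times\widehat A$ determines the sets $\varphi^{-1}(C_j\cap u_j^{-1}P)$. Translating them by $\sigma_{u_j}$ determines $\cP\circ\varphi$ up to $(\gamma+o(1))|V_n|$ errors, where $\gamma=\sum_{j>J}\mu(C_j)$. For $J$ large, a Hamming ball of this radius in $\cP^{V_n}$ has at most $e^{\epsilon|V_n|}$ elements. The new model thus has rate at least $\kappa(\beta-2\epsilon)$ on $\cP'$. Taking the supremum over $\beta$ and letting $\epsilon\to0$ gives $\hS(G'\act X')\ge\kappa\,\hS(G\act X)$.
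\end{proof}

\section{Fundamental groups, factors and Kazhdan groups}\label{sec:further}

The \emph{fundamental group} of an ergodic orbit relation is the set of constants of the stable orbit equivalences of the action with itself. Theorem~\ref{th:main} has the following immediate consequence.

\begin{corollary}[Trivial fundamental group]
If $G$ satisfies \eqref{hyp}, every free ergodic p.m.p.\ action of $G$ with $0<\hR<\infty$, or with $0<\hS<\infty$, has an orbit relation with trivial fundamental group.
\end{corollary}

Let $G$ be a product of two non-elementary hyperbolic groups. Popa and Vaes \cite{PV} showed that for each free ergodic p.m.p.\ action, $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes G$ up to unitary conjugacy. Any free ergodic p.m.p.\ action with an isomorphic crossed product is therefore orbit equivalent to $G\act X$.

\begin{corollary}[Entropy is an invariant of the factor]
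For such a group $G$, free ergodic p.m.p.\ actions $G\act X$ and $G'\act X'$ with $L^\infty(X)\rtimes G\cong L^\infty(X')\rtimes G'$ have the same Rokhlin entropy and the same maximal sofic entropy.
\end{corollary}

We end with the obstacle to extending Theorem~\ref{th:main} to Kazhdan groups. Let $\Gamma$ be an infinite finitely generated group, and let $(\Gamma_n)$ be a decreasing sequence of finite index normal subgroups with trivial intersection. Let $\Gamma\times\mathbb Z/2$ act on $\{0,1\}^\Gamma$ by the shift and the exchange of symbols. A model is essentially determined by its labels on half of the points, so $\hS\le\frac12\log2$. This action is stably orbit equivalent, with constant $2$, to the action of $\Gamma$ on the quotient by the exchange. Counting mod $2$ cocycles on the finite quotients, as in \cite{GS}, shows that the latter action has
\[
\hS\ge\Bigl(1+\limsup_n\frac{\dim H^1(\Gamma_n;\mathbb Z/2)}{[\Gamma:\Gamma_n]}\Bigr)\log2 .
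\]
So the conclusion of Theorem~\ref{th:main} for all Kazhdan groups would imply that their first mod $2$ homology grows sublinearly along such sequences. We do not know whether this holds.

\end{document}
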